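\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{maint}{Main Theorem}
\newtheorem*{mainc}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Quasi-isometrically rigid Artin groups in all dimensions above two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quasi-isometric rigidity and classification for a class of Artin groups of arbitrary dimension. The groups are assembled from standard parabolic subgroups along a graph of large girth. The pieces may be, for example, arbitrary irreducible spherical Artin groups of rank at least three. Every quasi-isometry between two groups of the class is at bounded distance from an isomorphism. Hence the quasi-isometry type determines the defining graph, and every finitely generated group quasi-isometric to one of these groups is virtually isomorphic to it. The class contains infinitely many groups of type FC in each dimension $n\ge 3$, and every Artin group is a standard parabolic subgroup of one of its members. Along the way we show that quasi-isometries between FC-type Artin groups preserve cosets of maximal spherical subgroups when the maximal cliques are large compared to their intersections.
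\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}
This article concerns the quasi-isometries of Artin groups of dimension at least three.

Huang and Osajda \cite{HO21} showed that Artin groups of type FC act geometrically on Helly graphs. One motivation they give is Gromov's program of quasi-isometric classification and rigidity, which for Artin groups had been developed mainly in the right-angled and the $2$-dimensional cases. We carry out this program for a class of Artin groups in which the dimension and the types of the spherical parabolic subgroups are unrestricted.

The class is described by a bipartite graph. An edge path in a graph is \emph{reduced} if it does not backtrack. An embedded cycle $C$ is \emph{tight} if every reduced path of length at most $12$ with both endpoints on $C$ is contained in $C$.

\begin{definition}\label{d:scaffold}
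A \emph{scaffold} is a finite connected bipartite simplicial graph $I$, with vertex classes $S$ and $\B$, such that
\begin{enumerate}
\item[(S1)] all vertices have degree at least $2$, and the girth is at least $34$;
\item[(S2)] every reduced path of length $6$ lies on a tight cycle;
\item[(S3)] an automorphism of $I$ that fixes some $s\in S$ and all neighbors of $s$ is trivial.
\end{enumerate}
Elements of $\B$ are called \emph{blocks}. We identify a block with the set of its neighbors, which is a subset of $S$.
\end{definition}

Scaffolds are easy to produce as finite covers of a fixed graph; see Proposition~\ref{p:scaffolds}. The elements of $S$ will be the Artin generators, and each block will carry an Artin group of the following kind.

\begin{definition}\label{d:linked}
A group is \emph{$k$-linked} if it is generated by finitely many undistorted free abelian subgroups $H_i$, each of finite rank at least $k$, such that the graph joining $i$ to $j$ whenever $H_i\cap H_j$ has rank at least $k-1$ is connected.
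\end{definition}

By Lemma~\ref{l:linked}, the following groups are $3$-linked:
\begin{enumerate}
\item spherical Artin groups of rank at least $3$;
\item Artin groups of rank at least $4$ whose proper standard parabolic subgroups are all spherical, such as the irreducible Euclidean ones;
\item $A_\Lambda\times\Z^2$, for any nontrivial Artin group $A_\Lambda$.
\end{enumerate}

\begin{definition}\label{d:admissible}
A defining graph $\Gamma$ is \emph{admissible} if its vertex set is the class $S$ of a scaffold and
\begin{enumerate}
\item[(A1)] every edge of $\Gamma$ joins two elements of a common block;
\item[(A2)] the standard parabolic subgroup $A_B$ is $3$-linked for every block $B$;
\item[(A3)] the edges with label at least $3$ form a connected graph with vertex set $S$.
\end{enumerate}
\end{definition}

For instance, take a scaffold whose blocks have at least three elements, and put an arbitrary irreducible spherical diagram on each block. The result is admissible and of type FC.

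Let $\varphi\colon\Gamma\to\Gamma'$ be an isomorphism of labeled graphs and let $\varepsilon\in\{\pm1\}$. Then $s\mapsto\varphi(s)^\varepsilon$ defines an isomorphism $\alpha\colon A_\Gamma\to A_{\Gamma'}$. We call the maps $x\mapsto a\,\alpha(x)$, with $a\in A_{\Gamma'}$, \emph{affine}. They are isomorphisms of Cayley graphs.

\begin{maint}
Let $\Gamma$ and $\Gamma'$ be admissible. Every $L$-quasi-isometry $A_\Gamma\to A_{\Gamma'}$ is at finite distance from a unique affine map. The distance is bounded in terms of $L$, $\Gamma$ and $\Gamma'$.
\end{maint}

The first step of the proof needs no scaffold and gives a result of independent interest.

\begin{theorem}\label{t:FC}
Let $\Gamma,\Gamma'$ be of type FC and let $r\ge 0$. Suppose that in both graphs every maximal clique has at least $r+2$ vertices, and distinct maximal cliques share at most $r$ vertices. Then every quasi-isometry $f\colon A_\Gamma\to A_{\Gamma'}$ induces a bijection $V\mapsto V'$ between the left cosets of maximal spherical standard parabolic subgroups, such that the Hausdorff distance between $f(V)$ and $V'$ is uniformly bounded.
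\end{theorem}

These results fall short of a classification of all FC-type Artin groups. Theorem~\ref{t:FC} says nothing about maximal cliques that share a face of codimension one, and in the Main Theorem two blocks share at most one generator. We have not tried to optimize the constants in Definition~\ref{d:scaffold}.

\subsection{Consequences of the Main Theorem}
The \emph{dimension} of an Artin group is the largest cardinality of a spherical set of generators.

\begin{mainc}
Let $\Gamma$ and $\Gamma'$ be admissible.
\begin{enumerate}
\item $A_\Gamma$ and $A_{\Gamma'}$ are quasi-isometric if and only if $\Gamma$ and $\Gamma'$ are isomorphic as labeled graphs.
\item The quasi-isometry group, the abstract commensurator and the automorphism group of $A_\Gamma$ all equal $A_\Gamma\rtimes(\Aut(\Gamma)\times\Z/2)$.
\item Every finitely generated group quasi-isometric to $A_\Gamma$ admits a homomorphism to $A_\Gamma\rtimes(\Aut(\Gamma)\times\Z/2)$ with finite kernel and finite index image.
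\end{enumerate}
Moreover:
\begin{enumerate}
\item[(4)] For every $n\ge3$ and every irreducible spherical type of rank $n$, there are infinitely many admissible graphs all of whose maximal cliques have this type. They are of type FC and of dimension $n$.
\item[(5)] Every Artin group $A_\Lambda$ is a standard parabolic subgroup of $A_\Gamma$ for some admissible $\Gamma$. If $\Lambda$ is of type FC, then $\Gamma$ can be chosen of type FC.
\end{enumerate}
\end{mainc}

\subsection{Comments on the items in the Corollary}\hfill

\medskip\noindent
(1) Right-angled Artin groups were classified up to quasi-isometry for trees by Behrstock--Neumann \cite{BN08}, for atomic graphs by Bestvina--Kleiner--Sageev \cite{BKS08}, and for finite outer automorphism group by Huang \cite{Hua17}. Classes of $2$-dimensional Artin groups were treated by Huang--Osajda \cite{HO17} and Huang--Osajda--Vaskou \cite{HOV24}. An admissible graph is neither right-angled nor $2$-dimensional.

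\medskip\noindent
(2) Crisp \cite{Cri05} computed automorphism groups and abstract commensurators for classes of triangle-free Artin groups of large type. We use his rigidity theorem for dihedral Artin groups. Our graph $\Theta$ in Section~\ref{s:theta} is modeled on his fixed set graph.

\medskip\noindent
(3) This is the form of rigidity obtained in dimension two in \cite{HO17,HOV24}. Condition (S3) is a version of the star-rigidity used there. Some assumption like (A3) is needed, since even atomic right-angled Artin groups have very large quasi-isometry groups \cite{BKS08}.

\medskip\noindent
(4), (5) The Artin groups of types $\widetilde A_n$ and $\widetilde C_n$ have finite index in mapping class groups of punctured spheres \cite{CC05}, so their quasi-isometries are described by \cite{BKMM12}. To our knowledge, they were the only Artin groups of dimension at least three for which rigidity in the sense of (3) was available in the literature.

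For groups of type FC our proofs use only classical results. For other groups we also use the asphericity of the Salvetti complex, proved recently in \cite{OAI26}.

\subsection{Sketch of the proof of the main result}
In the universal cover of the Salvetti complex, every cell of dimension at least two belongs to exactly one coset of a block subgroup. So the cycle carried by a $3$-dimensional quasiflat splits as a sum of cycles, one in each coset. One summand has nonzero degree, which forces the whole quasiflat to stay near one coset. It follows that a quasi-isometry permutes these cosets. Cycles carried by quasiflats are used in this spirit in \cite{BKS16}, and analogous conclusions for graphs of groups appear in \cite{KL97,MSW11}.

The quasi-isometry therefore induces an isomorphism of a graph $\Theta$, which records how the cosets intersect coarsely. This graph is a union of copies of the scaffold, one for each group element, and the copies satisfy a small cancellation condition. We recognize them by their tight cycles, following the strategy of \cite{Cri05,BKS08}. This replaces the quasi-isometry by a bijection preserving the cosets of the standard generators. Crisp's theorem shows that the bijection is affine.

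\subsection{Organization of the paper}
Section~\ref{s:prelim} collects the results that we quote. Section~\ref{s:flats} treats quasiflats and proves Theorem~\ref{t:FC}. Section~\ref{s:theta} studies the graph $\Theta$, and Section~\ref{s:main} proves the Main Theorem. In Section~\ref{s:cor} we construct scaffolds and deduce the Corollary.

\section{Preliminaries}\label{s:prelim}

\subsection{Coarse geometry of cosets}
Finitely generated groups carry left-invariant word metrics. An \emph{$L$-quasi-isometric embedding} has multiplicative and additive constants $L$. It is an \emph{$L$-quasi-isometry} if its image is $L$-dense. We write $N_R(\cdot)$ for the closed $R$-neighborhood. A set is \emph{coarsely contained} in $U$ if it lies in $N_R(U)$ for some $R$.

A left coset $U=gH$ is at finite Hausdorff distance from its stabilizer $\Stab(U)=gHg^{-1}$. The following fact is standard.

\begin{lemma}\label{l:coarse}
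Let $H,K$ be subgroups of a finitely generated group. For every $R$ there is $R'$ with $N_R(H)\cap N_R(K)\subset N_{R'}(H\cap K)$.
\end{lemma}

\begin{proof}
A point of $N_R(H)\cap N_R(K)$ is within $R$ of $H\cap Kb$ for some $b$ of length at most $2R$. There are finitely many such $b$, and each nonempty $H\cap Kb$ is a right coset of $H\cap K$.
\end{proof}

\subsection{Artin groups}
Let $\Gamma$ be a finite simplicial graph with vertex set $S$, whose edges $st$ carry integer labels $m_{st}\ge2$. Put $m_{st}=\infty$ if $s\neq t$ are not adjacent. The Artin group $A_\Gamma$ is generated by $S$, with one relation $sts\cdots=tst\cdots$ for each edge, both sides having length $m_{st}$. For $T\subset S$ let $A_T$ be the subgroup generated by $T$. The set $T$ is \emph{spherical} if it generates a finite subgroup of the associated Coxeter group. Spherical sets are cliques, and $\Gamma$ is of \emph{type FC} if all cliques are spherical.

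\begin{theorem}\label{t:parabolic}
Let $T,U\subset S$.
\begin{enumerate}
\item \textup{(\cite{Lek83})} $A_T$ is the Artin group of the full subgraph on $T$, and $A_T\cap A_U=A_{T\cap U}$.
\item \textup{(\cite{CP14})} Every geodesic word representing an element of $A_T$ uses only letters from $T^{\pm1}$. In particular, $A_T$ is isometrically embedded.
\end{enumerate}
\end{theorem}

For spherical $T$, the group $A_T$ is biautomatic \cite{Cha92}, so its finitely generated abelian subgroups are undistorted \cite[Theorem III.$\Gamma$.4.10]{BH99}. The square $\Delta_T^2$ of its fundamental element is central in $A_T$, and is represented by a positive word containing every letter of $T$ \cite{BS72}.

\begin{lemma}\label{l:linked}\hfill
\begin{enumerate}
\item Suppose that $B\subset S$ is a union of spherical sets, each of cardinality at least $k$, and that the graph joining two of these sets when they share at least $k-1$ elements is connected. Then $A_B$ is $k$-linked.
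\item If $A_\Lambda$ is a nontrivial Artin group, then $A_\Lambda\times\Z^2$ is $3$-linked.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $T$ be one of the spherical sets. For an ordering $t_1,\dots,t_n$ of $T$ put $T_j=\{t_1,\dots,t_j\}$, and consider the abelian subgroup
\[
\langle t_1,\Delta_{T_2}^2,\dots,\Delta_{T_n}^2\rangle .
\]
It is undistorted in $A_T$, hence in $A_B$. Positive words are geodesic, so by Theorem~\ref{t:parabolic}(2) no nontrivial power of $\Delta^2_{T_j}$ lies in $A_{T_{j-1}}$. Thus the subgroup is free abelian of rank $n$.

These subgroups generate $A_B$. Two orderings of $T$ that differ by an adjacent transposition give subgroups with $n-1$ common basis elements. For two spherical sets $T,T'$, orderings that begin with the same ordering of $T\cap T'$ give subgroups with $|T\cap T'|$ common basis elements. The required connectivity follows.

(2) Use the subgroups $\langle s\rangle\times\Z^2$, for $s$ a vertex of $\Lambda$.
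\end{proof}

For $2\le m\le\infty$ let $D_m$ be the Artin group on two generators $s,t$ with $m_{st}=m$. Let $L_m$ be the bipartite graph whose vertices are the left cosets of $\langle s\rangle$ and $\langle t\rangle$, with one edge joining $g\langle s\rangle$ to $g\langle t\rangle$ for each $g\in D_m$.

\begin{theorem}\label{t:dihedral}\hfill
\begin{enumerate}
\item \textup{(\cite[Lemma 6]{AS83})} The girth of $L_m$ is $2m$ for finite $m$. The graph $L_\infty$ is a tree.
\item \textup{(\cite[Proposition 40]{Cri05})} Let $3\le m<\infty$. An automorphism of $L_m$ that fixes the vertices $\langle s\rangle$ and $\langle t\rangle$ is either the identity or is induced by the automorphism $s\mapsto s^{-1}$, $t\mapsto t^{-1}$ of $D_m$.
\end{enumerate}
\end{theorem}

\subsection{Salvetti complexes}
Let $Y_\Gamma$ be the universal cover of the Salvetti complex. It is a locally finite cell complex on which $A_\Gamma$ acts freely and cocompactly. It has one cell $(g,T)$ of dimension $|T|$ for each $g\in A_\Gamma$ and each spherical $T$. Every face of $(g,T)$ has the form $(h,U)$ with $U\subset T$ and $h\in gA_T$. The $1$-skeleton is the Cayley graph.

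\begin{theorem}\label{t:aspherical}
The complex $Y_\Gamma$ is contractible.
\end{theorem}

For type FC this is due to Charney--Davis \cite{CD95}, with another proof in \cite{HO21}. The general case is \cite[Theorem 1.1]{OAI26}.

We give $Y_\Gamma$ an invariant proper length metric. The inclusion of the vertex set $A_\Gamma$ is then a quasi-isometry.

\section{Quasi-isometries preserve blocks}\label{s:flats}

In this section $\Gamma$ is an arbitrary defining graph.

\begin{definition}
A \emph{block system of level $r$} is a family $\B$ of subsets of $S$ such that every spherical set with more than $r$ elements is contained in exactly one member of $\B$. A \emph{block coset} is a left coset $V=gA_B$ with $B\in\B$.
\end{definition}

By Theorem~\ref{t:parabolic}(1), the set $V$ determines $B$. The cells $(h,T)$ with $h\in V$ and $T\subset B$ form a subcomplex $Y_V\subset Y_\Gamma$. It is a copy of the universal cover of the Salvetti complex of $A_B$, so it is contractible.

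Each cell of dimension greater than $r$ lies in exactly one $Y_V$. Hence, for $k>r$, a locally finite cellular $k$-chain decomposes uniquely as $z=\sum_V z_V$ with $z_V$ supported in $Y_V$. Moreover,
\begin{equation}\label{e:boundary}
\partial(z_V)=(\partial z)_V\qquad\text{if } k\ge r+2 .
\end{equation}

\subsection{Cycles carried by quasiflats}
Let $k\ge1$, let $q\colon\Z^k\to A_\Gamma$ be an $L$-quasi-isometric embedding, and put $Q=q(\Z^k)$. A constant is \emph{uniform} if it depends only on $L$, $k$ and $\Gamma$.

Since $Y_\Gamma$ is contractible and cocompact, every ball is null-homotopic in a concentric ball whose radius depends only on the original radius. So $q$ extends, skeleton by skeleton, to a cellular map $\R^k\to Y_\Gamma$ that sends unit cubes to sets of uniformly bounded diameter. This map is proper. The image of the fundamental cycle of $\R^k$ is a locally finite cycle $z(q)$, supported in a uniform neighborhood of $Q$. The same construction shows:
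\begin{itemize}
\item if $Q\subset V$, then $z(q)$ can be chosen in $Y_V$;
\item if $q_1$ and $q_2$ are at finite distance from $q$, then $z(q_1)-z(q_2)=\partial w$ for a locally finite chain $w$ whose support is coarsely contained in $Q$.
\end{itemize}

On a sufficiently sparse sublattice of $\Z^k$ the map $q$ is bi-Lipschitz. Extend the coordinates of its inverse to Lipschitz functions on $Y_\Gamma$. This gives a uniformly Lipschitz map $\rho\colon Y_\Gamma\to\R^k$ such that $\rho\circ q$ is uniformly close to the identity. The restriction of $\rho$ to each $N_R(Q)$ is proper. Thus every locally finite $k$-cycle $z$ supported in some $N_R(Q)$ has a \emph{degree}
\[
\deg z=\rho_*[z]\in H^{\mathrm{lf}}_k(\R^k)=\Z .
\]

\begin{lemma}\label{l:degree}
For chains supported in some $N_R(Q)$, the following hold.
\begin{enumerate}
\item If $q_1$ is at finite distance from $q$, then $\deg z(q_1)=1$.
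\item $\deg\partial w=0$.
\item If $\deg z\neq0$, then $\rho(\supp z)=\R^k$.
\item If $z=\sum_i z_i$ is a locally finite sum of cycles, all supported in the same $N_R(Q)$, and $\deg z\neq0$, then $\deg z_i\ne0$ for some $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
A continuous self-map of $\R^k$ at bounded distance from the identity is properly homotopic to the identity. This gives (1), and (2) is immediate. The degree can be computed in $H_k(\R^k,\R^k\setminus\{x\})$ for any point $x$, which gives (3). For (4), only finitely many $z_i$ meet the compact set $\rho^{-1}(0)\cap N_R(Q)$. The sum of the others has degree zero by (3).
\end{proof}

\begin{prop}\label{p:flats}
Fix a block system of level $r$.
\begin{enumerate}
\item If $k\ge r+2$, then $Q$ lies in a uniform neighborhood of a block coset.
\item If $k\ge r+1$, then $Q$ is coarsely contained in at most one block coset.
\end{enumerate}
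\end{prop}

\begin{proof}
(1) Put $z=z(q)$. By \eqref{e:boundary} every $z_V$ is a cycle. By Lemma~\ref{l:degree} there is $V$ with $\rho(\supp z_V)=\R^k$. Given $x\in\Z^k$, choose $y\in\supp z_V$ with $\rho(y)=x$. The point $y$ is uniformly close to $q(x')$ for some $x'\in\Z^k$. Applying $\rho$ shows that $x'$ is uniformly close to $x$. So $q(x)$ is uniformly close to $y\in Y_V$, and hence to $V$.

(2) Suppose that $Q$ is coarsely contained in both $V_1$ and $V_2$, with $V_1\ne V_2$. Choose maps $q_i\colon\Z^k\to V_i$ at finite distance from $q$, and cycles $z(q_i)$ in $Y_{V_i}$. Write $z(q_1)-z(q_2)=\partial w$ as above. The chain $w$ has dimension at least $r+2$, so \eqref{e:boundary} gives $z(q_1)=\partial(w_{V_1})$. This contradicts Lemma~\ref{l:degree}(1) and (2).
\end{proof}

\subsection{Images of block cosets}

\begin{theorem}\label{t:blocks}
Let $\Gamma$ and $\Gamma'$ have block systems of level $r$ in which every block subgroup is $(r+2)$-linked. Every $L$-quasi-isometry $f\colon A_\Gamma\to A_{\Gamma'}$ induces a bijection $V\mapsto V'$ of block cosets such that the Hausdorff distance between $f(V)$ and $V'$ is bounded by a constant depending only on $L$ and the two graphs with their block systems. Furthermore, no block coset is coarsely contained in a different one.
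\end{theorem}

\begin{proof}
Every block coset contains a quasi-isometrically embedded copy of $\Z^{r+2}$. So the last assertion follows from Proposition~\ref{p:flats}(2).

Let $V=gA_B$, and let $H_i\le A_B$ be subgroups as in Definition~\ref{d:linked}. They are undistorted in $A_\Gamma$ by Theorem~\ref{t:parabolic}(2). By Proposition~\ref{p:flats}, for each $h\in V$ and each $i$ there is a unique block coset $V'(h,i)$ that coarsely contains $f(hH_i)$. In fact $f(hH_i)\subset N_D(V'(h,i))$, where $D$ is independent of $f$, $V$, $h$ and $i$.

If $H_i\cap H_j$ has rank at least $r+1$, then Proposition~\ref{p:flats}(2), applied to $f(h(H_i\cap H_j))$, gives $V'(h,i)=V'(h,j)$. So $V'(h,i)$ does not depend on $i$. It does not change when $h$ is multiplied on the right by an element of $H_i$. Since the $H_i$ generate $A_B$, it does not depend on $h$ either. Call it $V'$. Then $f(V)\subset N_D(V')$.

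In the same way, a quasi-inverse of $f$ sends $V'$ into a uniform neighborhood of a block coset $V''$. Then $V$ is coarsely contained in $V''$, so $V''=V$. This gives the bound on the Hausdorff distance. By symmetry, $V\mapsto V'$ is a bijection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:FC}]
The maximal cliques form a block system of level $r$. They generate $(r+2)$-linked subgroups by Lemma~\ref{l:linked}(1). Apply Theorem~\ref{t:blocks}.
\end{proof}

\section{The graph of blocks and directions}\label{s:theta}

From now on $\Gamma$ is admissible, with scaffold $I$, and $A=A_\Gamma$. Since $I$ has no cycles of length $4$ or $6$, two blocks share at most one generator, and every clique of $\Gamma$ with at least two vertices lies in exactly one block. So $\B$ is a block system of level $1$, and Theorem~\ref{t:blocks} applies.

\subsection{Lines and directions}
A \emph{line} is a coset $g\langle s\rangle$ with $s\in S$. Let $X$ be the simplicial complex whose vertices are the elements of $A$, the lines and the block cosets, and whose simplices are the chains under inclusion. Every maximal simplex has the form $\{g\}\subset g\langle s\rangle\subset gA_B$ with $s\in B$. Make it a Euclidean right isosceles triangle with legs of length one and the right angle at the line.

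\begin{lemma}\label{l:cat0}
The complex $X$ is CAT(0). The fixed set of a nontrivial subgroup of $A$ is a convex subgraph of $X$, whose vertices are lines and block cosets.
\end{lemma}

\begin{proof}
The complex $X$ is the development of a simple complex of groups over the cone on $I$, with local groups $\{1\}$, $\langle s\rangle$ and $A_B$. By (A1), the direct limit of these groups is $A$. So $X$ is simply connected \cite[Chapter II.12]{BH99}. We check that embedded cycles in vertex links have length at least $2\pi$.

The link of an element is $I$, with edges of length $\pi/4$, and $I$ has girth at least $8$. The link of a line is a complete bipartite graph with edges of length $\pi/2$. The link of a block coset is the incidence graph of its elements and lines, with edges of length $\pi/4$. An embedded cycle with $4$ or $6$ edges in this link would give a relation $s^at^b=1$ or $s^at^bu^c=1$, with distinct generators and nonzero exponents. This contradicts Theorem~\ref{t:parabolic}(1). Hence $X$ is CAT(0) by \cite[Chapter II.5]{BH99}.

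The action preserves the three kinds of vertices, so fixed sets are subcomplexes. They are convex because $X$ is CAT(0). Finally, vertices that are elements of $A$ have trivial stabilizers.
\end{proof}

Two lines have the same \emph{direction} if they are at finite Hausdorff distance. By Lemma~\ref{l:coarse}, this holds exactly when their stabilizers, which are infinite cyclic, intersect nontrivially.

\begin{definition}
The bipartite simplicial graph $\Theta=\Theta_\Gamma$ has as vertices the directions and the block cosets. A direction $d$ is adjacent to a block coset $V$ if $V$ contains a line of direction $d$.
\end{definition}

\begin{lemma}\label{l:directions}\hfill
\begin{enumerate}
\item A line is coarsely contained in a block coset $V$ if and only if its direction is adjacent to $V$.
\item An unbounded set that is coarsely contained in two distinct block cosets is coarsely contained in a line.
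\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that a line $\ell$ is coarsely contained in $V$. By Lemma~\ref{l:coarse}, the group $K=\Stab(\ell)\cap\Stab(V)$ is nontrivial. Its fixed set is a connected graph containing the vertices $\ell$ and $V$, so it contains a line $\ell'\subset V$. The lines $\ell$ and $\ell'$ are both fixed by $K$, so they have the same direction. The converse is clear.

(2) Let the cosets be $V_1$ and $V_2$. The set is coarsely contained in $K=\Stab(V_1)\cap\Stab(V_2)$, so $K$ is nontrivial. The fixed set of $K$ is a connected graph containing two block cosets, so it contains a line $\ell$. Then $K\subset\Stab(\ell)$, and $\Stab(\ell)$ is coarsely contained in $\ell$.
\end{proof}

\begin{prop}\label{p:induced}
Let $\Gamma,\Gamma'$ be admissible and let $f\colon A_\Gamma\to A_{\Gamma'}$ be a quasi-isometry. The bijection of Theorem~\ref{t:blocks} extends to an isomorphism $\Theta_\Gamma\to\Theta_{\Gamma'}$.
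\end{prop}

\begin{proof}
By (S1), a line $\ell$ lies in two distinct block cosets. By Theorem~\ref{t:blocks} and Lemma~\ref{l:directions}(2), the set $f(\ell)$ is coarsely contained in a line $\ell'$. A quasi-isometric embedding $\Z\to\Z$ is coarsely surjective, so $f(\ell)$ and $\ell'$ are at finite Hausdorff distance. The same holds for a quasi-inverse of $f$. Hence $f$ induces a bijection of directions. Adjacency is preserved by Lemma~\ref{l:directions}(1).
\end{proof}

\subsection{Small cancellation}
For $g\in A$ define $\iota_g\colon I\to\Theta$ by sending $s$ to the direction of $g\langle s\rangle$ and $B$ to $gA_B$. This map is injective by Theorem~\ref{t:parabolic}(1). Call its image $I_g$. The subgraphs $I_g$ cover $\Theta$, and for a block coset $V$ we have
\begin{equation}\label{e:member}
V\text{ is a vertex of }I_g\iff g\in V .
\end{equation}
Let $\widehat\Theta$ be obtained from $\Theta$ by attaching a cone over each $I_g$.

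\begin{lemma}\label{l:pieces}\hfill
\begin{enumerate}
\item If $g\ne h$, then every reduced path in $I_g\cap I_h$ has length at most $4$.
\item The complex $\widehat\Theta$ is simply connected.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A reduced path of length $5$ in $I_g$ passes through three consecutive block cosets $gA_{B_1}$, $gA_{B_2}$, $gA_{B_3}$. By the girth assumption, $B_1\cap B_3=\emptyset$. If the path also lies in $I_h$, then $h\in gA_{B_1}\cap gA_{B_3}=\{g\}$.

(2) Sending each line to its direction defines a simplicial map from $X$ onto $\widehat\Theta$. Since $X$ is simply connected, it suffices to lift every loop up to homotopy. A loop in $\widehat\Theta$ is homotopic to a concatenation of paths $(V,d,V')$ in $\Theta$, with $d$ a direction. Choose lines $\ell\subset V$ and $\ell'\subset V'$ of direction $d$. By Lemma~\ref{l:cat0}, the fixed set of $\Stab(\ell)\cap\Stab(\ell')$ contains an edge path
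\[
V,\ \ell,\ V_1,\ \ell_1,\ \dots,\ \ell',\ V' .
\]
All lines on this path have direction $d$. Its image $(V,d,V_1,d,\dots,d,V')$ is homotopic to $(V,d,V')$ relative to the endpoints.
\end{proof}

The next statement is Greendlinger's lemma in the form used in graphical small cancellation theory; compare \cite{Gru15}. Subpaths of closed paths are understood cyclically.

\begin{lemma}\label{l:greendlinger}
Let $\gamma$ be a nontrivial cyclically reduced closed path in $\Theta$. There are a subpath $R$ of $\gamma$ and a path $P$ of length at most $12$ such that $RP$ is a nontrivial cyclically reduced closed path in some $I_g$. In particular, $R$ has length at least $22$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:pieces}(2), the path $\gamma$ bounds a van Kampen diagram in which each face is assigned an element $g$ and has its boundary mapped into $I_g$. Choose such a diagram with the fewest faces and, subject to that, the fewest edges.

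The boundary of each face is cyclically reduced. Otherwise we could fold two consecutive edges of that face, or delete a spur, and reduce the diagram. The two sides of an interior edge are assigned different elements. Indeed, if two distinct faces with the same element share an edge, erasing the edge merges them. If one face lies on both sides of an edge, then the face encloses a subdiagram, which can be erased together with the edge.

Thus every face has perimeter at least $34$. By Lemma~\ref{l:pieces}(1), every interior arc has length at most $4$. So every interior face has at least nine arcs. The diagram has no spurs, because $\gamma$ is cyclically reduced. A diagram with these properties has a face whose boundary consists of a subpath $R$ of the boundary path and a concatenation $P$ of at most three interior arcs \cite[Theorem 9.4]{MW02}. This face gives the lemma.
\end{proof}

\begin{lemma}\label{l:convex}
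A reduced path in $\Theta$ of length at most $12$ with both endpoints in $I_g$ is contained in $I_g$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a shortest counterexample. Its first and last edges are not in $I_g$. Its endpoints are distinct, since by Lemma~\ref{l:greendlinger} the graph $\Theta$ has girth at least $22$. Let $\beta$ be a shortest path in $I_g$ from the end of $\alpha$ to its start. Then $\alpha\beta$ is cyclically reduced. Apply Lemma~\ref{l:greendlinger} to it, obtaining $RP\subset I_h$.

At least $10$ edges of $R$ lie in $\beta$, and they form at most two segments. One segment has length at least $5$, so $h=g$ by Lemma~\ref{l:pieces}(1). Therefore $R$ contains neither the first nor the last edge of $\alpha$. As $R$ is longer than $\alpha$, it is a subpath of $\beta$. But $P$ is a shorter path in $I_g$ between the same endpoints. This contradicts the choice of $\beta$.
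\end{proof}

\begin{prop}\label{p:tight}
The tight cycles of $\Theta$ are exactly the cycles $\iota_g(C)$, where $g\in A$ and $C$ is a tight cycle of $I$.
\end{prop}

\begin{proof}
The cycles $\iota_g(C)$ are tight by Lemma~\ref{l:convex}. Conversely, let $\gamma$ be a tight cycle of $\Theta$, and take $RP\subset I_g$ from Lemma~\ref{l:greendlinger}. By tightness, $P$ lies in $\gamma$. So $RP$ is a nontrivial cyclically reduced closed path in the circle $\gamma$, and it must cover $\gamma$. Hence $\gamma\subset I_g$, and $\gamma$ is tight in this subgraph.
\end{proof}

\section{Quasi-isometries are close to affine maps}\label{s:main}

Let $\Gamma$ and $\Gamma'$ be admissible. We use primes for the objects associated with $\Gamma'$. Let $\psi\colon\Theta\to\Theta'$ be an isomorphism that sends block cosets to block cosets.

\subsection{Recovering group elements}

\begin{prop}\label{p:chambers}
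There is a bijection $F\colon A\to A'$ with $\psi(I_g)=I'_{F(g)}$ for all $g\in A$.
\end{prop}

\begin{proof}
Fix $g$. Let $P$ be a reduced path of length $5$ or $6$ in $I_g$. By (S1), (S2) and Proposition~\ref{p:tight}, it lies on a tight cycle of $\Theta$. So $\psi(P)$ lies on a tight cycle of $\Theta'$, and hence in some $I'_h$. By Lemma~\ref{l:pieces}(1), the element $h=h(P)$ is unique. In particular, the two subpaths of length $5$ of a reduced path of length $6$ have the same value of $h$.

Two reduced paths of length $5$ with the same last oriented edge can be prolonged in the same way until their last five edges agree. So $h(P)$ depends only on the last oriented edge $e$ of $P$, and we write it as $h(e)$. We have $h(e)=h(e')$ whenever $ee'$ is a reduced path. For a reduced path $P=e_1\cdots e_5$ with reverse $\bar P$, we get
\[
h(e_5)=h(P)=h(\bar P)=h(\bar e_1)=h(\bar e_5).
\]
Thus $h$ does not depend on the orientation of an edge, and it agrees on adjacent edges. Since $I_g$ is connected, $h$ is constant. Call its value $F(g)$. Then $\psi(I_g)\subset I'_{F(g)}$.

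The same argument gives a map $F'$ for $\psi^{-1}$. Then $I_g\subset I_{F'F(g)}$, so $F'F(g)=g$ by Lemma~\ref{l:pieces}(1). Likewise $FF'$ is the identity, and the inclusions are equalities.
\end{proof}

By \eqref{e:member}, the map $F$ sends each block coset $V$, viewed as a subset of $A$, onto $\psi(V)$.

\begin{prop}\label{p:affine}
The bijection $F$ is affine.
\end{prop}

\begin{proof}
For $g\in A$, consider the isomorphism
\[
\varphi_g=(\iota'_{F(g)})^{-1}\circ\psi\circ\iota_g\colon I\to I' .
\]
It satisfies $F(gA_B)=F(g)A'_{\varphi_g(B)}$. A generator $s$ lies in two distinct blocks $B_1,B_2$, and $B_1\cap B_2=\{s\}$. Intersecting the two cosets gives
\begin{equation}\label{e:lines}
F(g\langle s\rangle)=F(g)\langle\varphi_g(s)\rangle .
\end{equation}
The elements $g$ and $gs$ lie in the same coset of $\langle s\rangle$, and in the same coset of $A_B$ for every block $B$ containing $s$. So $\varphi_g$ and $\varphi_{gs}$ agree on $s$ and on its neighbors in $I$. By (S3) they are equal. Hence $\varphi=\varphi_g$ is independent of $g$.

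Let $s,t\in S$ be distinct. The cosets of $A_{\{s,t\}}$ are the classes of the equivalence relation generated by the cosets of $\langle s\rangle$ and of $\langle t\rangle$. By \eqref{e:lines}, the map $F$ sends $gA_{\{s,t\}}$ onto $F(g)A'_{\{\varphi(s),\varphi(t)\}}$. It induces an isomorphism $L_m\to L_{m'}$, where $m=m_{st}$ and $m'=m_{\varphi(s)\varphi(t)}$. Theorem~\ref{t:dihedral}(1) gives $m=m'$. So $\varphi$ defines an isomorphism of labeled graphs $\Gamma\to\Gamma'$.

If $3\le m<\infty$, apply Theorem~\ref{t:dihedral}(2) to the map $x\mapsto F(g)^{-1}F(gx)$ on $A_{\{s,t\}}$. It gives a sign $\varepsilon$ such that
\[
F(gs^k)=F(g)\varphi(s)^{\varepsilon k}\quad\text{and}\quad F(gt^k)=F(g)\varphi(t)^{\varepsilon k}\qquad\text{for all }k\in\Z .
\]
By (A3), there is therefore a sign $\varepsilon(g)$ for which the first formula holds for every $s\in S$. Computing $F(gs^2)$ from $g$ and from $gs$ shows that $\varepsilon(gs)=\varepsilon(g)$. So the sign is constant. It follows that $F(x)=F(1)\alpha(x)$, where $\alpha$ is the isomorphism given by $s\mapsto\varphi(s)^\varepsilon$.
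\end{proof}

\subsection{Proof of the Main Theorem}
Let $f\colon A\to A'$ be an $L$-quasi-isometry. Proposition~\ref{p:induced} gives an isomorphism $\psi$. Propositions~\ref{p:chambers} and~\ref{p:affine} then give an affine map $F$. By Theorem~\ref{t:blocks}, there is $D=D(L,\Gamma,\Gamma')$ with $f(V)\subset N_D(F(V))$ for every block coset $V$.

Fix two disjoint blocks $B_1',B_2'$ of $\Gamma'$. For $g\in A$, the cosets $F(g)A'_{B_1'}$ and $F(g)A'_{B_2'}$ are images of block cosets containing $g$. Hence
\[
F(g)^{-1}f(g)\in N_D(A'_{B_1'})\cap N_D(A'_{B_2'}) .
\]
The two subgroups intersect trivially, so by Lemma~\ref{l:coarse} the right-hand side is a bounded set. It depends on neither $g$ nor $f$. This gives the uniform bound.

Two affine maps at finite distance induce the same bijection of block cosets, by the last assertion of Theorem~\ref{t:blocks}, provided that affine maps send block cosets to block cosets. They do. Indeed, if $\alpha$ is induced by an isomorphism $\varphi\colon\Gamma\to\Gamma'$ and a sign, then $\alpha(A_B)=A'_{\varphi(B)}$. Each block $B$ spans a connected subgraph of $\Gamma$, because a $3$-linked group is freely indecomposable. By Theorem~\ref{t:blocks}, the subgroup $A'_{\varphi(B)}$ is at finite Hausdorff distance from a unique block coset $V'$, and hence stabilizes $V'$. If $s,t\in\varphi(B)$ are adjacent, then $\langle s,t\rangle$ is not cyclic and so fixes no line. By Lemma~\ref{l:cat0} it fixes only one block coset, namely $A'_{B'}$ for the block $B'$ containing $s$ and $t$. Thus $V'=A'_{B'}$ and $\varphi(B)\subset B'$. The same argument for $\varphi^{-1}$ gives $\varphi(B)=B'$.

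Since every element is the intersection of the block cosets containing it, two affine maps at finite distance are equal. \qed

\section{Examples and consequences}\label{s:cor}

\subsection{Existence of scaffolds}

\begin{prop}\label{p:scaffolds}
For every $n\ge3$ there are scaffolds of arbitrarily large size in which every block has exactly $n$ elements.
\end{prop}

\begin{proof}
We first construct a graph all of whose connected covers satisfy (S3). Let $N$ be even and large compared to $n$. Let $I_0$ be the incidence graph between $S_0=\{1,\dots,N\}$ and the family of $n$-element subsets of $S_0$ with sum at most $3N/2$. For each $i$, this family contains the union of $\{i\}$ with any $(n-1)$-element subset of $\{1,\dots,n+1\}\setminus\{i\}$. So $I_0$ is connected and all its degrees are at least $2$.

For $1\le i<N$, the difference $\deg(i)-\deg(i+1)$ is the number of $(n-1)$-element subsets of $S_0\setminus\{i,i+1\}$ with sum exactly $3N/2-i$. This number is positive. To see this, first choose $n-3$ elements of $\{1,\dots,n-1\}\setminus\{i,i+1\}$. The last two elements must have a prescribed sum between $N/3$ and $3N/2$. The number of pairs with such a sum grows linearly in $N$, and at most $n-1$ of these pairs are excluded.

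Thus the elements of $S_0$ have pairwise distinct degrees, and each block is determined by its neighbors. Let $I$ be a connected cover of $I_0$. An automorphism of $I$ that fixes a vertex preserves the bipartition and the degrees, so it commutes with the projection to $I_0$. It is then a deck transformation with a fixed point, and hence trivial.

Now we choose the cover. Let $\mathcal T$ be the universal cover of $I_0$, with free deck group $G$. The graph $I_0$ has no leaves and is not a cycle, so every reduced path in it extends to a cyclically reduced closed path. Hence there are finitely many axes $\lambda\subset\mathcal T$ of nontrivial elements of $G$ such that every reduced path of length $6$ in $\mathcal T$ lies on a translate of one of them.

Let $Z$ be the stabilizer of one such axis $\lambda$. It is cyclic and acts cocompactly on $\lambda$. So the elements $x\in G\setminus Z$ with $d(\lambda,x\lambda)\le12$ form finitely many double cosets $Zx_jZ$. Finitely generated subgroups of free groups are separable \cite{Hal49}. Therefore there is a finite index normal subgroup $K$ of $G$ with $x_j\notin KZ$ for all $j$ and all the chosen axes. Passing to a smaller $K$, we may assume that $I=\mathcal T/K$ has girth at least $34$ and is as large as we wish.

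Since $K$ is normal, it misses every $Zx_jZ$. Hence an element $x\in K$ with $d(\lambda,x\lambda)\le12$ preserves $\lambda$. In particular, the image $C$ of $\lambda$ in $I$ is an embedded cycle. A reduced path of length at most $12$ with endpoints on $C$ lifts to a geodesic from $\lambda$ to $x\lambda$, for some $x\in K$. Then $x\lambda=\lambda$, so the geodesic lies in $\lambda$. Thus $C$ is tight, and so are its images under deck transformations. This proves (S2).
\end{proof}

\subsection{Proof of the Corollary}
Let $E=A_\Gamma\rtimes(\Aut(\Gamma)\times\Z/2)$ be the group of affine self-maps of $A_\Gamma$.

\medskip\noindent
(1) This is immediate from the Main Theorem.

\medskip\noindent
(2) By the Main Theorem, the quasi-isometry group is $E$. An isomorphism $\theta$ between finite index subgroups defines a quasi-isometry, so it is at finite distance from an affine map $F(x)=a\,\alpha(x)$. For $h$ in the domain of $\theta$, the affine maps $x\mapsto F(hx)$ and $x\mapsto\theta(h)F(x)$ are at finite distance, so they are equal. Taking $x=1$ gives $\theta(h)=a\,\alpha(h)a^{-1}$. Conversely, the automorphism $h\mapsto a\,\alpha(h)a^{-1}$ is at finite distance from $F$. So distinct affine maps give automorphisms that differ on every finite index subgroup.

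\medskip\noindent
(3) Let $H$ be quasi-isometric to $A_\Gamma$. Left multiplication in $H$ gives a proper cobounded quasi-action on $A_\Gamma$ by uniform quasi-isometries. By the Main Theorem, each $h\in H$ acts uniformly close to a unique $F_h\in E$. By uniqueness, $h\mapsto F_h$ is a homomorphism. The resulting action on the Cayley graph is proper and cobounded. The group $E$ also acts properly and coboundedly on this graph, so the kernel is finite and the image has finite index.

\medskip\noindent
(4) Take the scaffolds of Proposition~\ref{p:scaffolds} and put the given diagram on every block. Condition (A2) follows from Lemma~\ref{l:linked}(1). Condition (A3) holds because the diagram is irreducible and the scaffold is connected. The maximal cliques are the blocks.

\medskip\noindent
(5) We may assume that $\Lambda$ has $k\ge1$ vertices. Take a scaffold whose blocks have $n=k+2$ elements. On one block $B_0$ put the defining graph of $A_\Lambda\times\Z^2$, and on all other blocks put the diagram of type $A_n$. Condition (A2) follows from Lemma~\ref{l:linked}. By (S2), any two elements of $B_0$ are joined in the scaffold by a path avoiding the vertex $B_0$. So the scaffold stays connected when $B_0$ is removed, and (A3) follows. The graph $\Lambda$ is a full subgraph of the resulting graph $\Gamma$. Every clique of $\Gamma$ lies in a block, so $\Gamma$ is of type FC whenever $\Lambda$ is. \qed

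\end{document}
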